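\documentclass{article}
\usepackage{amsmath,amssymb,theorem}

\def\Aut{{\rm Aut}}
\def\tr{{\rm tr}}
\def\eps{\varepsilon}
\def\AA{\mathcal{A}}
\def\SS{\mathcal{S}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\one{\mathbf{1}}
\def\T{{\sf T}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theorembodyfont{\rmfamily}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{\medskip\noindent{\bf Proof. }}{\hfill$\square$\medskip}
\newenvironment{proof*}[1]{\medskip\noindent{\bf Proof of #1.}}{\hfill$\square$\medskip}

\title{\bf Limits of transitive graphs and\\ Jordan's theorem for association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

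\medskip

\begin{abstract}
We prove that Jordan's theorem on finite linear groups holds for all
association schemes: a scheme with a faithful representation of
dimension $m$ splits into a number of blocks bounded in terms of $m$,
each with a transitive abelian group of automorphisms. We deduce that
a limit of graphs from association schemes has an automorphism group
with abelian identity component, and we show that this condition
characterizes the limits of finite node-transitive graphs among
node-transitive graphons. As a further application we classify the
primitive association schemes with any given multiplicity, up to
finitely many exceptions.
\end{abstract}

\section{Introduction}

Lov\'asz and Szegedy \cite{LS} attached a compact automorphism group
to every graphon, and showed that the graphons on which this group is
transitive are the Cayley graphons of compact groups. They set the
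goal of determining the automorphism group of a limit of finite
node-transitive graphs, and proved that it has a transitive subgroup
which is abelian by profinite. Their tool was Jordan's theorem: a
finite subgroup of $O(m)$ has an abelian subgroup of index bounded in
terms of $m$. In this paper we characterize these limits, and we show
that their abelian structure is already forced by a counting property
much weaker than transitivity.

We call a graph {\it coherent} if its adjacency matrix belongs to an
association scheme, commutative or not. Equivalently, the
$2$-dimensional Weisfeiler--Leman algorithm gives all nodes the same
color. Node-transitive graphs are coherent. So are strongly regular
and distance-regular graphs, many of which have no nontrivial
automorphism. Our main result (Theorem \ref{THM:JORDAN}) is Jordan's
theorem for association schemes. If a scheme is embedded in $\R^m$ so
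that inner products are constant on its relations, then it splits into
a number of blocks bounded in terms of $m$, and each block is an orbit
of a finite abelian subgroup of $O(m)$ acting on it by automorphisms.
No group is given in advance, and the main task is to construct one.

For graph limits this has the following consequences. The automorphism
group of any limit of coherent graphs has an abelian identity
component. If the underlying space of the limit is connected, then the
limit is a Cayley graphon on an abelian group (Theorem
\ref{THM:LIMIT}). A graphon is a limit of finite node-transitive
graphs if and only if it is node-transitive and the identity component
of its automorphism group is abelian (Theorem \ref{THM:CHAR}). For
comparison, every compact metrizable group is the automorphism group
of some graphon \cite{Ch}.

The main theorem also applies to the classification of schemes with a
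small multiplicity. The earlier results known to us need a polynomial
structure or a very small dimension. Godsil \cite{Go} proved that,
apart from complete multipartite graphs, only finitely many
distance-regular graphs have an eigenvalue of given multiplicity
$m\ge3$. Martin and Williford \cite{MW} proved the corresponding
statement for the first multiplicity of $Q$-polynomial schemes. Bannai
and Bannai \cite{BB} and Bannai and Zhao \cite{BZ} classified the
symmetric schemes embedded in $\R^3$. We show that for every $m$, all
but finitely many primitive schemes with a nontrivial multiplicity $m$
come from affine groups over prime fields (Theorem \ref{THM:PRIM}). In
particular, for odd $m$ only finitely many of them are symmetric. A
related result, on pseudocyclic schemes of large rank, is due to
Muzychuk and Ponomarenko \cite{MP}.

Several ideas in the proofs have been used before. Bounding a valency
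by packing nearest neighbors on a sphere appears in \cite{BB,MW}.
Locating a point by its inner products with a spanning set is close to
the bound on bases of Evdokimov and Ponomarenko \cite{EP}. Our passage
from local to global symmetry resembles the local theorem of Delone,
Dolbilin, Shtogrin and Galiulin \cite{DDSG}. The approximation of
compact groups by finite ones goes back to Turing \cite{Tu}, and
Gelander \cite{Ge} used it to describe the limits of finite
homogeneous metric spaces. We use Jordan's theorem for groups, and do
not give a new proof of it.

\section{Preliminaries}

\subsection{Association schemes}

An {\it association scheme} on a finite set $X$ is a linear space
$\AA$ of real $X\times X$ matrices with the following properties. It
contains the identity matrix and the all-one matrix $\one$; it is
closed under transposition, the matrix product and the entrywise
product $\circ$; and all its members have constant diagonal. We recall
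some elementary facts (see \cite{BI}).

There is a partition of $X\times X$ into {\it basic relations} $r$
whose $0$-$1$ matrices $A_r$ form a basis of $\AA$. One of them is the
diagonal. By a {\it relation} we always mean a union of basic
relations. For a relation $r$ we put $r(x)=\{y:(x,y)\in r\}$. The {\it
valency} $|r(x)|$ does not depend on $x$, and the reversed relation
$r^*$ has the same valency. If $r,s,t$ are basic and $(x,y)\in r$,
then the number of points $z$ with $(x,z)\in s$ and $(z,y)\in t$
depends only on $r,s,t$. Every basic relation meets every column, so a
matrix in $\AA$ is determined by any one of its columns. The spectral
projections and the pseudoinverse of a symmetric matrix in $\AA$ are
polynomials in this matrix, so they belong to $\AA$. An {\it
automorphism} is a permutation of $X$ preserving every basic relation.

A {\it congruence} is a relation $\theta$ which is an equivalence
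relation. Its classes, called {\it blocks}, have equal size, and their
number is the {\it index} of $\theta$. The connected components of any
symmetric relation are the blocks of a congruence. The scheme is {\it
primitive} if its only congruences are the diagonal and $X\times X$.
The matrices in $\AA$ supported on $\theta$ form an algebra, and
restriction to a block $Y$ maps this algebra isomorphically onto an
association scheme on $Y$. The matrices in $\AA$ that are constant on
every product of two blocks define the {\it quotient scheme} on the
set of blocks.

\subsection{Representations}

A {\it representation} of $\AA$ in $\R^m$ is a map $x\mapsto
v_x\in\R^m$ whose Gram matrix $(\langle v_x,v_y\rangle)$ belongs to
$\AA$. It is {\it faithful} if it is injective. The distance
$\|v_x-v_y\|$ is constant on basic relations, so the fibers of $v$ are
the blocks of a congruence, and $v$ gives a faithful representation of
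the quotient scheme. The restriction of $v$ to a block of any
congruence is a representation of the scheme on that block.

Direct sums and tensor products of representations are
representations. So are the maps $x\mapsto(1,v_x)$ and, for $A\in\AA$,
\[
(Av)_x=\sum_y A(x,y)v_y .
\]
The following observation is used in both halves of the main proof.

\begin{lemma}\label{LEM:DIM}
If $v$ is a representation in $\R^m$, then the maps $Av$ $(A\in\AA)$
form a linear space of dimension at most $m$.
\end{lemma}

\begin{proof}
Let $E$ be the Gram matrix of $v$. We have $Av=0$ if and only if
$EA^\T=0$, so the space in question has the same dimension as $E\AA$.
A matrix in $E\AA$ is determined by its first column, which lies in
the column space of $E$.
\end{proof}

For a reflexive symmetric relation $T$, let $T^j$ be the relation
formed by the pairs at distance at most $j$ in the graph $T$.

\begin{lemma}\label{LEM:SPAN}
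Let $v$ be a representation in $\R^m$, let $T$ be a reflexive
symmetric relation, and let $Y$ be the connected component of $x$ in
$T$. Then $v(Y)$ and $v(T^{m^2}(x))$ span the same subspace.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:DIM}, the maps $A_T^j(v\otimes v)$ $(j\ge0)$ span a
space of dimension at most $m^2$. Hence this space is spanned by those
with $j<m^2$. If $b\in\R^m$ is orthogonal to $v(T^{m^2}(x))$, then
\[
\bigl\langle b\otimes b,\,(A_T^j(v\otimes v))_x\bigr\rangle
=\sum_y A_T^j(x,y)\langle b,v_y\rangle^2
\]
vanishes for $j<m^2$, and so for all $j$. All terms are nonnegative,
so $b$ is orthogonal to $v(Y)$.
\end{proof}

We also use the usual volume bound: a ball of radius $R$ in $\R^d$
contains at most $(2R/\delta+1)^d$ points at mutual distances at least
$\delta$.

\subsection{Graphons and their automorphisms}

We use the terminology of \cite{Lo}. A sequence of graphs $G_n$
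converges to the graphon $W$ if the homomorphism densities $t(F,G_n)$
tend to $t(F,W)$ for every graph $F$. This is equivalent to
convergence in the cut distance, and every sequence has a convergent
subsequence. Graphons with the same homomorphism densities are {\it
weakly isomorphic}. For a graph $F$ with one labeled node, $t_x(F,W)$
is the density with this node fixed at $x$. A {\it Cayley graphon} on
a compact metrizable group $H$ has the form $f(gh^{-1})$, where
$f:H\to[0,1]$ is measurable and $f(g)=f(g^{-1})$.

Let $\lambda_1,\lambda_2,\dots$ be the nonzero eigenvalues of $W$, in
decreasing order of absolute value, with orthonormal eigenfunctions
$f_1,f_2,\dots$. For $\lambda>0$, let $d$ be the number of indices
with $|\lambda_i|\ge\lambda$, and let $\Lambda$ be the diagonal matrix
of these eigenvalues. Let $\mu_\lambda$ be the distribution of the
vector $(f_1(x),\dots,f_d(x))$ for a random point $x$. Its support
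$S_\lambda$ is compact and spans $\R^d$. Let $\Gamma_\lambda$ be the
group of matrices in $O(d)$ that commute with $\Lambda$ and preserve
$\mu_\lambda$. A different choice of eigenfunctions changes these
objects only by an orthogonal transformation.

As $\lambda\to0$, the sets $S_\lambda$ and the groups $\Gamma_\lambda$
form inverse systems under coordinate projections. By Lemmas 18 and 21
of \cite{LS}, the inverse limit $S$ of the sets is the canonical
compact space underlying $W$, and the inverse limit of the groups is
the automorphism group $\Aut(W)$. The reader may take these as
definitions. The graphon is {\it node-transitive} if $\Aut(W)$ is
transitive on $S$. We denote the identity component of a compact group
$H$ by $H^0$. The next facts are Theorem 29, Corollary 33 and (the
proof of) Theorem 31 in \cite{LS}.

\begin{prop}\label{PROP:LS}
{\rm(a)} A graphon $W$ is node-transitive if and only if $t_x(F,W)$ is
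almost everywhere constant for every graph $F$ with one labeled node.

{\rm(b)} A limit of node-transitive graphs is node-transitive.

{\rm(c)} If a closed subgroup $H$ of $\Aut(W)$ is transitive on $S$,
then $W$ is weakly isomorphic to a Cayley graphon on $H$.
\end{prop}

We need one more known fact (\cite{Sz}; see also \cite{LS}, Lemma 17).

\begin{prop}\label{PROP:CONV}
Let $G_n\to W$, and suppose that neither $\lambda$ nor $-\lambda$ is
an eigenvalue of $W$. Let $\Lambda_n$ and $\mu^n_\lambda$ be defined
as above for the graphon of $G_n$. Then along a subsequence, and with
a suitable choice and order of the eigenfunctions,
$\Lambda_n\to\Lambda$ and $\mu^n_\lambda\to\mu_\lambda$ weakly.
\end{prop}

Indeed, the graphons can be placed on a common probability space so
that their integral operators converge in norm. Then the eigenvalues
in question converge, and along a subsequence their eigenfunctions
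converge in $L^2$.

\section{Jordan's theorem for association schemes}

\subsection{The main theorem}

\begin{theorem}\label{THM:JORDAN}
For every $m$ there is a number $C(m)$ with the following property.
Every association scheme with a faithful representation $v$ in $\R^m$
has a congruence $\theta$ of index at most $C(m)$ such that

\smallskip

{\rm(a)} every basic relation contained in $\theta$ has valency at
most $C(m)$;

\smallskip

{\rm(b)} for every block $Y$ of $\theta$, the set $v(Y)$ is an orbit
of a finite abelian subgroup of $O(m)$, which acts on $Y$ by
automorphisms of the scheme on $Y$.
\end{theorem}

\begin{example}
Let $H$ be a finite subgroup of $O(d)$. The sets $\{(x,xg):x\in H\}$
are the basic relations of a scheme on $H$, and the inclusion
$H\subset\R^{d\times d}$ is a faithful representation. The blocks of a
congruence are the cosets of a subgroup $K$, and the automorphisms of
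the scheme on $K$ are the left translations. So (b) says that $K$ is
abelian, which is Jordan's theorem.
\end{example}

\begin{example}
Two regular $n$-gons in orthogonal planes of $\R^4$ form an orbit of
the group $\Z_n\wr\Z_2$, whose orbits on pairs define a scheme. The
basic relation joining the two polygons has valency $n$. So (a) cannot
be extended to all basic relations.
\end{example}

We first prove (a). Then we show that in a scheme with bounded
valencies, a bounded neighborhood of a point determines the whole
configuration, which gives many automorphisms. In this section {\it
bounded} means bounded in terms of $m$, and also of $k$ when the
valencies are assumed to be at most $k$.

\subsection{Bounding the valencies}

\begin{lemma}\label{LEM:VALENCY}
A scheme with a faithful representation $v$ in $\R^m$ has a congruence
of bounded index in which all basic relations have bounded valency.
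\end{lemma}

\begin{proof}
We enlarge a reflexive symmetric relation $T$ in steps, starting from
the diagonal. Suppose that $T$ currently has valency $a$. Let $\eta$
be the congruence formed by its connected components, let $L_x$ be the
span of $v(\eta(x))$, and let $\pi_x$ be the orthogonal projection
onto $L_x$. Put $b=a^{m^3}$.

\begin{claim}\label{CL:PROJ}
For every basic relation $r$ and every $x$, the vectors $\pi_xv_y$
with $y\in r(x)$ take at most $b$ different values.
\end{claim}

Let $N=T^{m^2}$, so that $|N(x)|\le a^{m^2}$. The multiset of the
basic relations containing the pairs $(z,y)$, $z\in N(x)$, is the same
for all $y\in r(x)$. Hence the numbers $\langle v_z,v_y\rangle$ with
$z\in N(x)$ and $y\in r(x)$ take at most $a^{m^2}$ values. By Lemma
\ref{LEM:SPAN}, $L_x$ has a basis consisting of at most $m$ vectors
$v_z$ with $z\in N(x)$. The inner products of $v_y$ with this basis
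determine $\pi_xv_y$, and the Claim follows.

\begin{claim}\label{CL:GRASS}
The map $x\mapsto\pi_x$ is a representation in $\R^{m\times m}$, with
the inner product $\tr(\pi_x\pi_y)$.
\end{claim}

Let $E$ be the Gram matrix of $v$, and let $B\in\AA$ be the
pseudoinverse of $E\circ A_\eta$. This matrix is block diagonal, and
its blocks are the pseudoinverses of the Gram matrices of the blocks
of $\eta$. Therefore
\[
\pi_x=\sum_{y,z\in\eta(x)}B(y,z)\,v_yv_z^\T ,
\]
and so
\[
\tr(\pi_x\pi_{x'})=\sum_{y\in\eta(x)}\sum_{y'\in\eta(x')}
(BEB)(y,y')\,E(y,y').
\]
This is the $(x,x')$ entry of $A_\eta\bigl((BEB)\circ E\bigr)A_\eta\in\AA$,
proving the Claim.

\smallskip

In particular, $\dim L_x=\tr(\pi_x^2)$ does not depend on $x$, and
$\theta=\{(x,y):L_x=L_y\}$ is a congruence. If $(x,y)\in\theta$, then
$\pi_xv_y=v_y$. Since $v$ is faithful, Claim \ref{CL:PROJ} shows that
every basic relation in $\theta$ has valency at most $b$. If any two
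distinct projections $\pi_x$ are at distance at least $1$, then the
index of $\theta$ is at most $(2\sqrt m+1)^{m^2}$, and we stop.

Otherwise let $\delta<1$ be the smallest distance between distinct
projections, and let $r$ be a basic relation on which
$\|\pi_x-\pi_y\|=\delta$. Fix $x$. By the volume bound, there are at
most $3^{m^2}$ different subspaces $L_y$ with $y\in r(x)$. The map
$\pi_x$ is injective on each of them, because $z\in L_y$ and
$\pi_xz=0$ imply $\|z\|=\|(\pi_y-\pi_x)z\|\le\delta\|z\|$. So a point
$y\in r(x)$ is determined by $L_y$ and $\pi_xv_y$. By Claim
\ref{CL:PROJ}, the valency of $r$ is at most $3^{m^2}b$.

Replace $T$ by $T\cup r\cup r^*$, which has valency at most
$a+2\cdot3^{m^2}b$. The new subspace at $x$ contains the old subspaces
$L_x$ and $L_y$ for $y\in r(x)$. These are distinct and have the same
dimension, so the dimension has increased. Hence we stop after at most
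$m$ steps, with $a$ and $b$ bounded.
\end{proof}

\subsection{From local to global symmetry}

In this subsection all basic relations have valency at most $k$, and
$v$ is a faithful representation in $\R^m$. For $z\in\R^m$, let
\[
\varphi(z)=(1,z)^{\otimes 2k}.
\]
The group $O(m)$ acts orthogonally on the space of these tensors, and
$\varphi(gz)=g\varphi(z)$.

A set $Z\subset\R^m$ with at most $k$ elements is determined by the
tensor $\sum_{z\in Z}\varphi(z)$. Indeed, this tensor determines the
sum over $Z$ of every polynomial of degree at most $2k$. If $Z'$ is
another such set and $z$ belongs to just one of $Z$ and $Z'$, then
there is a polynomial of this degree which is $1$ at $z$ and $0$ on
the rest of $Z\cup Z'$.

For a basic relation $r$, put
\[
M_r(x)=\sum_{y\in r(x)}\varphi(v_y).
\]
The map $x\mapsto\varphi(v_x)$ is a representation of dimension
$(m+1)^{2k}$. By Lemma \ref{LEM:DIM}, there is a set $\Sigma$ of
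boundedly many basic relations, which we take to contain the diagonal,
such that every basic relation $r$ satisfies an identity
\begin{equation}\label{EQ:REC}
M_r(x)=\sum_{s\in\Sigma}c_{r,s}M_s(x)\qquad(x\in X).
\end{equation}
The coefficients do not depend on $x$. We define
\[
v^+_x=\bigl(M_s(x):~s\in\Sigma\bigr).
\]
This is a faithful representation of bounded dimension, in a space on
which $O(m)$ acts orthogonally.

\begin{lemma}\label{LEM:PLUS}
If $g\in O(m)$ and $gv^+_x=v^+_{x'}$, then $g$ maps $v(r(x))$ onto
$v(r(x'))$ for every basic relation $r$.
\end{lemma}

\begin{proof}
By \eqref{EQ:REC}, we have $gM_r(x)=M_r(x')$. The two sides are the
sums of $\varphi$ over the two sets in question, and each set has at
most $k$ elements.
\end{proof}

Now apply the same construction to $v^+$ in place of $v$, with some
set $\Sigma'$ of basic relations, and let $u=(v^+)^+$. The group
$O(m)$ again acts on the space of $u$. We call $g\in O(m)$ a {\it
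symmetry} if there is an automorphism $\hat g$ of the scheme such that
$gv_y=v_{\hat gy}$ for all $y$. In this case $gu_y=u_{\hat gy}$ as
well.

\begin{lemma}\label{LEM:LOCAL}
{\rm(a)} If $g\in O(m)$ and $gu_x=u_{x'}$ for one pair of points
$x,x'$, then $g$ is a symmetry and $\hat gx=x'$.

\smallskip

{\rm(b)} The symmetries have boundedly many orbits on $X$.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{LEM:PLUS} applied to $v^+$, the map $g$ takes
$v^+(r(x))$ onto $v^+(r(x'))$ for every $r$. These sets cover
$v^+(X)$, so there is a permutation $\hat g$ with $\hat gx=x'$ and
$gv^+_y=v^+_{\hat gy}$ for all $y$. By Lemma \ref{LEM:PLUS} applied to
$v$, the map $g$ takes $v(r(y))$ onto $v(r(\hat gy))$ for all $r$ and
$y$. Choosing the diagonal for $r$ gives $gv_y=v_{\hat gy}$. The other
relations then show that $\hat g$ is an automorphism.

\smallskip

(b) Let $N$ consist of the pairs $(x,z)$ such that $y\in s'(x)$ and
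$z\in s(y)$ for some point $y$ and some $s'\in\Sigma'$, $s\in\Sigma$.
This is a reflexive relation of bounded valency $h$. Any two points of
any set $N(x)$ form a pair in the composition of $N^*$ and $N$. This
composition has valency at most $h^2$, so it consists of at most $h^2$
basic relations.

For each $x$, list the points of $N(x)$ as $z_1=x,z_2,\dots,z_h$, and
record the basic relation containing each pair $(z_i,z_j)$. There are
at most $h^{2h^2}$ possible records. Suppose that $x$ and $x'$ have
the same record, with lists $(z_i)$ and $(z'_i)$. The two Gram
matrices are equal, so some $g\in O(m)$ satisfies $gv_{z_i}=v_{z'_i}$
for all $i$. The vector $u_x$ is computed from the vectors $v_{z_i}$
by a formula which depends only on the record and commutes with
$O(m)$. Hence $gu_x=u_{x'}$, and (a) applies.
\end{proof}

\subsection{Abelian blocks}

We can now apply Jordan's theorem to the group of symmetries. The
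orbits of the resulting abelian subgroup need not form a congruence,
and the next lemma takes care of this.

\begin{lemma}\label{LEM:BLOCKS}
Suppose that all basic relations have valency at most $k$, and let $v$
be a faithful representation in $\R^m$. Then there are a finite
abelian group $H$ of symmetries and a congruence of bounded index such
that every block is contained in an orbit of $H$.
\end{lemma}

\begin{proof}
We may assume that $v(X)$ spans $\R^m$, letting $H$ act trivially on
the orthogonal complement of the span. Then the group $\Gamma$ of
symmetries is finite. By Jordan's theorem \cite{CR} it has an abelian
subgroup of bounded index. In a suitable orthonormal basis, this
subgroup is contained in a group
\[
D=SO(2)^i\times\{\pm1\}^{m-2i}.
\]
Let $H=D\cap\Gamma$. By Lemma \ref{LEM:LOCAL}(b), the group $H$ has
boundedly many orbits on $X$. By Lemma \ref{LEM:LOCAL}(a), two points
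$x,y$ lie in the same orbit of $H$ if and only if $u_x,u_y$ lie in the
same orbit of $D$.

The invariant polynomials of a compact linear group separate its
orbits, and by Hilbert's theorem they form a finitely generated
algebra. There are boundedly many possibilities for $D$ and for its
action on the space of $u$. So the orbits of $D$ are separated by
invariant polynomials of bounded degree. By interpolation, there is a
bounded $j$ such that the indicator function of each orbit of $H$ is a
polynomial of degree at most $j$ in $u_x$.

The functions on $X$ given by such polynomials form the column space
of the Gram matrix of $(1,u)^{\otimes j}$. The orthogonal projection
$P$ onto this space therefore belongs to $\AA$, and its rank $\rho$ is
bounded. Let $n=|X|$, and let $p_x$ be the column of $P$ indexed by
$x$. Since $P$ has constant diagonal, $\|p_x\|^2=\rho/n$. Consider the
relation
\[
T=\{(x,y):~\|p_x-p_y\|<n^{-1/2}\}.
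\]
By the volume bound, it has at most $(2\sqrt\rho+1)^\rho$ connected
components. If $f$ is the indicator function of an orbit of $H$ and
$(x,y)\in T$, then $Pf=f$, and so
\[
|f(x)-f(y)|=|\langle f,p_x-p_y\rangle|\le\sqrt n\,\|p_x-p_y\|<1 .
\]
Thus $f(x)=f(y)$, and the components of $T$ are the required blocks.
\end{proof}

\begin{proof*}{Theorem \ref{THM:JORDAN}}
Let $\theta_0$ be the congruence given by Lemma \ref{LEM:VALENCY},
with blocks $Y_1,\dots,Y_q$. Apply Lemma \ref{LEM:BLOCKS} to the
scheme on each $Y_i$, obtaining a group $H_i$ and a congruence on
$Y_i$. This congruence is the restriction of a unique relation
$\theta_i\subseteq\theta_0$. Restriction to $Y_i$ is an isomorphism of
algebras, so $\theta_i$ is reflexive, symmetric and transitive on the
whole of $X$. Its blocks have equal size, so it has bounded index.

The congruence $\theta=\theta_1\cap\dots\cap\theta_q$ has bounded
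index and satisfies (a). Let $Y\subseteq Y_i$ be one of its blocks.
The group $H_i$ acts on $Y_i$ by automorphisms, so it permutes the
blocks of $\theta$ in $Y_i$. Since $Y$ lies in a single orbit of
$H_i$, the stabilizer of $Y$ in $H_i$ is transitive on $Y$. This
proves (b).
\end{proof*}

Recall that a finite subset of the unit sphere is a {\it spherical
$t$-design} if every polynomial of degree at most $t$ has the same
average on the set as on the sphere.

\begin{corollary}
If $m\ge3$, then the image of a representation of an association
scheme in $\R^m$ is not a spherical $t$-design for any $t\ge4C(m)$.
\end{corollary}

\begin{proof}
Passing to the quotient scheme, we may assume that the representation
is faithful. Each abelian group in Theorem \ref{THM:JORDAN} has an
invariant subspace of dimension $1$ or $2$. If $\pi$ is the projection
onto it, then the corresponding orbit satisfies an equation
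$\|\pi x\|^2-c=0$, which does not hold identically on the sphere. The
product of the squares of these polynomials vanishes on the image, but
has positive average on the sphere.
\end{proof}

\section{Limits of coherent graphs}

\subsection{The underlying space and the automorphism group}

By a {\it flat torus} in $\R^d$ we mean an orbit of a closed connected
abelian subgroup of $O(d)$; it may be a single point. It is a compact
connected analytic submanifold, and its induced Riemannian metric is
flat.

\begin{theorem}\label{THM:LIMIT}
Let $W$ be a limit of coherent graphs.

\smallskip

{\rm(a)} For every $\lambda>0$, the set $S_\lambda$ is a disjoint
union of finitely many flat tori of the same dimension.

\smallskip

{\rm(b)} The group $\Aut(W)^0$ is abelian.

\smallskip

{\rm(c)} If $S$ is connected, then $W$ is weakly isomorphic to a
Cayley graphon on a compact connected abelian group.
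\end{theorem}

\begin{proof}
Let $G_n\to W$, where the graphs $G_n$ are coherent. A slight decrease
of $\lambda$ does not change $S_\lambda$, so we may assume that
Proposition \ref{PROP:CONV} applies. We pass to subsequences freely.

Let $v_x\in\R^d$ be the vector of values of the chosen eigenfunctions
of $G_n$ at the node $x$. Both $(\langle v_x,v_y\rangle)$ and
$(\langle\Lambda_nv_x,v_y\rangle)$ are polynomials in the adjacency
matrix. So $v$ is a representation, its image $X_n$ carries the
quotient scheme, and both matrices descend to this scheme. The measure
$\mu^n_\lambda$ is uniform on $X_n$, and all points of $X_n$ have norm
$\sqrt d$.

By Theorem \ref{THM:JORDAN}, the set $X_n$ splits into $q\le C(d)$
orbits $H_{n,i}z_{n,i}$ of equal size, where the groups $H_{n,i}\le
O(d)$ are finite and abelian. Each group preserves the function
$\langle\Lambda_nx,y\rangle$ on its own orbit. We may assume that $q$
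is fixed, that $z_{n,i}\to z_i$, and that $H_{n,i}$ converges in the
Hausdorff metric to a set $H_i$, which is a closed abelian subgroup.
Any weak limit of the uniform measures on $H_{n,i}$ is an
$H_i$-invariant measure on $H_i$, so it is the Haar measure. Hence
$\mu_\lambda$ is the average of the invariant probability measures on
the orbits $H_iz_i$, and
\begin{equation}\label{EQ:FORM}
\langle\Lambda gx,gy\rangle=\langle\Lambda x,y\rangle
\qquad(g\in H_i,~x,y\in H_iz_i).
\end{equation}
Splitting these orbits into connected components and collecting equal
ones, we get
\[
\mu_\lambda=\sum_j c_j\,{\rm vol}_{O_j},
\]
where the $O_j$ are finitely many distinct flat tori, ${\rm
vol}_{O_j}$ is the Riemannian volume, and $c_j>0$.

\begin{claim}
The tori $O_j$ are disjoint and have the same dimension.
\end{claim}

All points of $X_n$ have the same multiset of distances to the points
of $X_n$. Every point of $S_\lambda$ is a limit of points of the sets
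$X_n$, so the measure $\mu_\lambda(B(x,\eps))$ of a ball is
independent of its center $x\in S_\lambda$. Let $e$ be the smallest
dimension of the tori. Dividing by the volume of the $e$-dimensional
ball of radius $\eps$ and letting $\eps\to0$, we see that
\begin{equation}\label{EQ:DENS}
\sum_{j:~x\in O_j,~\dim O_j=e}c_j
\end{equation}
is independent of $x\in S_\lambda$. It is positive, so the tori of
dimension $e$ cover $S_\lambda$, and there is no torus of larger
dimension. By analyticity, each $O_j$ meets every other torus in a
nowhere dense subset of $O_j$. So it has a point lying on no other
torus, and the value of \eqref{EQ:DENS} equals $c_j$ for every $j$. At
a common point of two tori the value would be at least twice as large.
This proves the Claim, and with it (a).

\smallskip

The group $\Gamma_\lambda^0$ preserves each $O_j$ and acts on it by
isometries. A connected group of isometries of a flat torus consists
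of translations. Hence every commutator in $\Gamma_\lambda^0$ fixes
$S_\lambda$ pointwise. Since $S_\lambda$ spans $\R^d$, the group
$\Gamma_\lambda^0$ is abelian. The image of $\Aut(W)^0$ in
$\Gamma_\lambda$ lies in $\Gamma_\lambda^0$ for every $\lambda$, and
(b) follows.

If $S$ is connected, then so is its projection $S_\lambda$. Thus there
is only one torus, $S_\lambda=H_1z_1$, and $H_1$ preserves
$\mu_\lambda$. By \eqref{EQ:FORM} it commutes with $\Lambda$. So
$\Gamma_\lambda$ is transitive on the connected set $S_\lambda$, and
hence so is $\Gamma_\lambda^0$. The inverse limit of the groups
$\Gamma_\lambda^0$ is a compact connected abelian subgroup of
$\Aut(W)$, which is transitive on $S$ by compactness. Proposition
\ref{PROP:LS}(c) now gives (c).
\end{proof}

\begin{example}
Let $W$ be a graphon on the unit sphere of $\R^m$, $m\ge3$, which
depends only on the distance and is not essentially constant. Some
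eigenfunction is nonconstant, so the rotations give a nontrivial
homomorphism $SO(m)\to\Aut(W)^0$. Its image is not abelian, since
$SO(m)$ is perfect. So $W$ is node-transitive, but it has positive cut
distance from the set of all coherent graphs.
\end{example}

\subsection{Limits of node-transitive graphs}

\begin{theorem}\label{THM:CHAR}
For a graphon $W$, the following are equivalent.

\smallskip

{\rm(i)} $W$ is a limit of finite Cayley graphs.

{\rm(ii)} $W$ is a limit of finite node-transitive graphs.

{\rm(iii)} $W$ is node-transitive, and it is a limit of coherent
graphs.

{\rm(iv)} $W$ is node-transitive, and $\Aut(W)^0$ is abelian.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). A node-transitive graph is coherent, since
the matrices commuting with its automorphisms form a scheme. So (ii)
implies (iii) by Proposition \ref{PROP:LS}(b), and (iii) implies (iv)
by Theorem \ref{THM:LIMIT}.

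Assume (iv). By Proposition \ref{PROP:LS}(c), we may assume that $W$
is the Cayley graphon of a function $f$ on $H=\Aut(W)$. The graphons
satisfying (i) form a closed set, so we may approximate $W$ in steps.

The images of $H$ in the groups $\Gamma_\lambda$ are compact Lie
groups. Their identity components are images of $H^0$, so they are
tori. The continuous functions that factor through one of these images
are dense in $L^1(H)$. After symmetrizing and truncating an
approximation, we may assume that $H$ is a Lie group, $H^0$ is a
torus, and $f$ is continuous.

Every compact Lie group has a finite subgroup meeting all its
components \cite{BS}. Let $K$ be such a subgroup of $H$, and let
$T_j=\{t\in H^0:t^j=1\}$. This is a finite normal subgroup of $H$, and
the uniform measures on the finite groups $T_jK$ converge weakly to
the Haar measure of $H$. Since $f$ is continuous, the Cayley graphons
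of its restrictions to these groups converge to $W$. So we may assume
that $H$ is finite.

Form a random Cayley graph $G$ on $H\times\Z_q$ by including each
inverse pair $\{(h,a),(h^{-1},-a)\}$ of nonidentity elements
independently, with probability $f(h)$. Map the nodes of a fixed graph
$F$ to the group at random. Looking at the second coordinate, we see
that with probability $1-O(1/q)$ the edges of $F$ give distinct
inverse pairs of nonidentity elements. Hence $t(F,G)$ has expectation
$t(F,W)+O(1/q)$. The same fact for two disjoint copies of $F$ shows
that its variance is $O(1/q)$. Letting $q\to\infty$, we obtain (i).
\end{proof}

For no fixed $k$ does the $k$-dimensional Weisfeiler--Leman algorithm
recognize node-transitivity \cite{FKPV}. The next corollary shows that
when $k$ is large, a graph in which this algorithm cannot tell the
nodes apart is nevertheless close to a Cayley graph.

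\begin{corollary}
For every $\eps>0$ there is a $k$ with the following property. Let $G$
be a coherent graph such that $t_x(F,G)$ is independent of $x$ for
every graph $F$ with at most $k$ nodes, one of them labeled. Then $G$
is at cut distance less than $\eps$ from a finite Cayley graph.
\end{corollary}

\begin{proof}
Otherwise, take a convergent sequence of counterexamples with
$k\to\infty$, and let $W$ be its limit. The variance of $t_x(F,\cdot)$
is a polynomial in homomorphism densities, so it vanishes for $W$.
Thus $W$ is node-transitive by Proposition \ref{PROP:LS}(a), and it is
a limit of Cayley graphs by Theorem \ref{THM:CHAR}. This is a
contradiction.
\end{proof}

\begin{remark}
A limit of coherent graphs need not be node-transitive: consider the
constant sequence formed by an intransitive strongly regular graph.
For limits that are not node-transitive, Theorem \ref{THM:LIMIT} gives
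only necessary conditions, and we leave their characterization open.
\end{remark}

\section{Primitive schemes with a small multiplicity}

Our last application is a classification theorem. For a prime $p$ and
a group $K\le GL_d(\F_p)$, the {\it affine scheme} of $K$ is the
scheme on $\F_p^d$ whose basic relations are the sets $\{(x,y):y-x\in
R\}$, where $R$ is an orbit of $K$. It is primitive if and only if $K$
is irreducible, and its multiplicities are the sizes of the orbits of
$K$ on the dual space.

In any scheme, a nonprincipal irreducible character of multiplicity
$m$ gives a Hermitian idempotent of rank $m$ in the complexified
algebra. Its real part is the Gram matrix of a nonconstant
representation of dimension at most $2m$. For {\it symmetric} schemes
(those whose matrices are all symmetric) the idempotent is real, and
the dimension is $m$.

\begin{theorem}\label{THM:PRIM}
For every $m$ there is an $n_0$ such that every primitive scheme with
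more than $n_0$ points and a nonconstant representation in $\R^m$ is
isomorphic to the affine scheme of an irreducible group $K\le
GL_d(\F_p)$, where $p$ is a prime, $d\le m$ and $|K|\le m!$.
\end{theorem}

\begin{proof}
We assume throughout that the number $n$ of points is large in terms
of $m$. By primitivity the representation $v$ is faithful, and the
congruence in Theorem \ref{THM:JORDAN} has a single block. So all
valencies are at most $k=C(m)$, and the scheme has a transitive
abelian group $H$ of automorphisms. We identify the points with the
elements of $H$, written additively.

The basic relations have the form $\{(x,y):y-x\in R\}$, where the {\it
basic sets} $R$ partition $H$. We write $a\sim b$ if $a$ and $b$ lie
in the same basic set. By primitivity, every basic set other than
$\{0\}$ generates $H$. We use Schur's theorem on multipliers
(\cite{Wi}, Theorem 23.9): if $t$ is coprime to $n$ and $R$ is a basic
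set, then $tR$ is a basic set.

\begin{claim}
The group $H$ is elementary abelian.
\end{claim}

Let $p$ be the smallest prime dividing $n$, and let $R$ be the basic
set of an element of order $p$. Let $U$ be the group of units $t$
modulo $n$ with $t\equiv1\pmod p$. By Schur's theorem, $tR=R$ for
$t\in U$. If $b\in R$ has order $q$, then the set $Ub\subseteq R$ has
$\phi(q)/(p-1)$ elements if $p\mid q$, and $\phi(q)$ elements
otherwise, where $\phi$ is Euler's function. This number is at most
$k$. If $p\le k+1$, then all elements of $R$ have bounded order, and
so $n$ is bounded. Hence all primes dividing $n$ exceed $k+1$, and
then $|Ub|\le k$ forces $q=p$. Since $R$ generates $H$, the Claim
follows.

\smallskip

Let $\SS$ be the space of complex functions on $H$ that are constant
on basic sets. It is an algebra with unit under convolution, so its
Fourier transform is an algebra with unit under pointwise
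multiplication. Hence there is a partition of the characters of $H$
into {\it dual basic sets} $\Delta$ such that the functions
$\sum_{\chi\in\Delta}\chi$ form a basis of $\SS$.

The function $a\mapsto\langle v_0,v_a\rangle$ belongs to $\SS$. Its
Fourier support $\Delta_0$ is a union of dual basic sets, and
$|\Delta_0|\le m$, since this is the rank of the Gram matrix. As $v$
is faithful, the characters in $\Delta_0$ separate the points of $H$.
So $H=\F_p^d$ with $d\le m$, and $p$ is large.

Let $\Delta$ be any union of dual basic sets with $|\Delta|<p$. By
Schur's theorem, the power sums $\sum_{\chi\in\Delta}\chi(a)^t$ with
$1\le t\le|\Delta|$ belong to $\SS$. By Newton's identities,
\begin{equation}\label{EQ:MULTI}
a\sim b\quad\Longrightarrow\quad
\{\chi(a):\chi\in\Delta\}=\{\chi(b):\chi\in\Delta\}
\text{ as multisets.}
\end{equation}
In particular, every symmetric function of the characters in
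$\Delta_0$ belongs to $\SS$. Every character is a monomial in these.
Symmetrizing the monomial, we see that every dual basic set has at
most $m!$ elements.

Embed $H$ in $\F_p^{\Delta_0}$ using the characters in $\Delta_0$. The
permutations $\sigma$ of $\Delta_0$ act linearly on this space, and by
\eqref{EQ:MULTI}, $a\sim b$ implies that $b=\sigma a$ for some
$\sigma$. Let $K$ be the group of those $\sigma$ for which $\sigma
H=H$ and $\sigma a\sim a$ for all $a\in H$.

\begin{claim}\label{CL:RARE}
If $\sigma\notin K$, then at most $m!\,n/p$ elements $a\in H$ satisfy
$\sigma a\in H$ and $\sigma a\sim a$.
\end{claim}

If $\sigma H\ne H$, then these elements lie in a proper subspace of
$H$. Otherwise $\sigma$ fails to preserve some function in $\SS$, so
there are a dual basic set $\Delta$ and $\chi_0\in\Delta$ with
$\chi_0\circ\sigma\notin\Delta$. By \eqref{EQ:MULTI}, each of the
elements in question satisfies $\chi_0(\sigma a)=\chi(a)$ for some
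$\chi\in\Delta$. These equations define at most $m!$ proper subspaces,
which proves the Claim.

\smallskip

Call $a\in H$ {\it good} if its basic set is $Ka$. By Claim
\ref{CL:RARE}, at most $(m!)^2n/p$ elements are not good. Now let
$a\sim b$ be arbitrary. Choose $c\in H$ so that $c$ and $a-c$ are
good, and
\[
(\sigma-\tau)c\ne b-\tau a
\]
whenever $\sigma,\tau\in K$ act differently on $H$. These requirements
exclude at most $3(m!)^2n/p<n$ elements. Since $a=c+(a-c)$ and $a\sim
b$, the regularity of the scheme gives $b=c'+c''$ with $c'\sim c$ and
$c''\sim a-c$. Thus $b=\sigma c+\tau(a-c)$ for some $\sigma,\tau\in
K$. By the choice of $c$, they act identically on $H$, and so
$b=\sigma a$.

The basic sets are therefore the orbits of $K$. Its image in
$GL_d(\F_p)$ has order at most $m!$, and it is irreducible by
primitivity.
\end{proof}

\begin{corollary}
For every odd $m$, there are only finitely many primitive symmetric
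association schemes with a nonprincipal multiplicity equal to $m$.
\end{corollary}

\begin{proof}
If such a scheme is large, then it is an affine scheme with $p$ odd.
By symmetry, every dual basic set is closed under inversion. No
nontrivial character is its own inverse, so all nonprincipal
multiplicities are even.
\end{proof}

For even $m$ there are infinitely many: take a prime $p\equiv1\pmod m$
and the subgroup of order $m$ in $\F_p^\times$.

Gowers \cite{Gow} showed that dense Cayley graphs are quasirandom when
the group has no nontrivial representation of small dimension. Theorem
\ref{THM:PRIM} gives a statement of the same kind in which primitivity
replaces the group.

\begin{corollary}
Let $G_n$ be a convergent sequence of graphs, each with its adjacency
matrix in a primitive association scheme. If the numbers of nodes tend
to infinity and are not prime powers, then the limit graphon is
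constant.
\end{corollary}

\begin{proof}
Let $G_n$ have $N$ nodes, degree $D$ and adjacency matrix $A$, and fix
$\eps>0$. The matrix $A-(D/N)\one$ belongs to the scheme, and the sum
of the squares of its eigenvalues is at most $N^2$. An eigenvalue of
absolute value at least $\eps N$ would have multiplicity at most
$\eps^{-2}$, and its spectral projection would be the Gram matrix of a
nonconstant representation of at most this dimension. For large $N$
this is impossible by Theorem \ref{THM:PRIM}. Hence $A-(D/N)\one$ has
operator norm $o(N)$, so the cut distance of $G_n$ from the constant
graphon $D/N$ tends to $0$.
\end{proof}

\end{document}
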